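\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Constrained Willmore minimizers near rectangular classes]{Constrained Willmore minimizers near every non-square rectangular conformal class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heller and Ndiaye showed that $(1,2)$-equivariant tori minimize the Willmore energy in the conformal classes $(a,b)$ with $b\ne1$ close to $1$ and $a$ small. We identify the minimizers in $3$-space for every $b\neq1$ and small $a$, and show that they are unique. They are $(1,2)$-equivariant exactly when $1/\sqrt3<b<\sqrt3$. For the remaining $b$ they have no continuous symmetry. The minimal energy is real analytic in $a\ge0$, and we compute its derivative at $a=0$ for all these $b$. It is strictly concave in $a$ throughout the equivariant range.
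\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the results}

The Willmore energy of an immersed torus is $\W(f)=\int H^2dA$ in $\R^3$, or $\int(H^2+1)dA$ in $S^3$. It is M\"obius invariant, and Marques and Neves \cite{MN} proved that the Clifford torus minimizes it. A finer problem is to determine
\[
\omega(a,b)=\inf\{\W(f)\mid f\colon \C/2\pi(\Z+(a+ib)\Z)\to S^3\text{ a conformal immersion}\}
\]
and the surfaces attaining it. Minimizers exist when $\omega<8\pi$ \cite{KS2}. The classes $(a,b)$, $(-a,b)$ and $(a,b)/(a^2+b^2)$ give the same problem, so we take $a\ge0$ and $b>1$. ``Up to invariance'' means up to M\"obius transformations and reparametrizations.

Each rectangular class $(0,b)$ contains an embedded torus of revolution $f^b$ of constant mean curvature in $S^3$, with energy $w(b)<8\pi$ \cite{KSS}. For $b\le\sqrt3$ it is the homogeneous torus, and $w(b)=\pi^2(b+1/b)$. For $b>\sqrt3$ it is the $2$-lobed Delaunay torus. Ndiaye and Sch\"atzle \cite{NS} proved that $f^b$ is the minimizer for $b$ close to $1$. Its stability for all $b$ is known from \cite{KL,HHN2}.

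The closest earlier work is that of Heller and Ndiaye \cite{HN1,HN2}. For $b\neq1$ in an unspecified neighborhood of $1$ and small $a>0$, they showed that certain $(1,2)$-equivariant tori are minimizers. These tori are invariant under $(z_1,z_2)\mapsto(e^{2it}z_1,e^{-it}z_2)$. They also showed that $\omega(\cdot,b)$ is concave near $0$ and real analytic for $a\ne0$. We remove the restriction that $b$ be close to $1$.

\begin{The}[Main Theorem]\label{main}
There are a positive continuous function $b\mapsto a^b$ on $(1,\infty)$ and a real analytic function
\[
b_*(a)=\sqrt3-\frac{a}{11\sqrt3}+O(a^2)
\]
such that the following holds for all $b>1$ and $0\le a<a^b$.
\begin{enumerate}
\item The class $(a,b)$ contains exactly one minimizer $f_{(a,b)}$, up to invariance. It converges smoothly to $f_{(0,b)}=f^b$ as $a\to0$.
\item Let $a>0$. If $b\le b_*(a)$, then $f_{(a,b)}$ is $(1,2)$-equivariant. If $b>b_*(a)$, it is invariant under no one-parameter group of M\"obius transformations.
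\item On each of the regions $b\le b_*(a)$ and $b\ge b_*(a)$, the function $\omega$ is real analytic in $(a,b)$ up to the boundary, including $a=0$. We have $\omega(a,b)=w(b)+\alpha^ba+O(a^2)$ with $\alpha^b=\pi^2\Lambda(\vartheta_2)>0$, given explicitly in Lemma \ref{picard}.
\item For $1<b<\sqrt3$,
\begin{equation}\label{expansion}
\frac{\omega(a,b)}{\pi^2}=b+\frac1b+\Big(\frac4b+\frac6{b^3}\Big)a-\frac{2b^6+27b^4+76b^2-27}{2b^5(b^2+4)}\,a^2+O(a^3).
\end{equation}
There is $b_1>\sqrt3$ such that $\omega(\cdot,b)$ is strictly concave on $[0,a^b)$ for $1<b<b_1$.
\end{enumerate}
\end{The}

Applying the symmetry $(a,b)\mapsto(a,b)/(a^2+b^2)$, we obtain the exact range of validity of the theorem of \cite{HN1}.

\begin{Cor}
Let $b>0$, $b\ne1$. The minimizers in the classes $(a,b)$ with small $a>0$ are equivariant if and only if $1/\sqrt3<b<\sqrt3$.
\end{Cor}

Part (2) contradicts the conjecture of Heller and Pedit \cite{HP} that minimizers are always $(1,2)$-equivariant. The case $a=0$ of part (1) is the $2$-lobe conjecture in codimension one (see \cite{HP}, and \cite{HHN3} for a proposed approach). It is a necessary step towards $a\neq0$, and we include a proof. The theorem does not cover all conformal classes: $a^b$ is not explicit, and $b=1$ is not treated. We also do not prove concavity for $b\ge b_1$.

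The plan of the proof (stability, local classification, reduction from global to local) is that of \cite{HN1}. Section \ref{strategy} states the three intermediate theorems, and Sections \ref{stability}--\ref{global} prove them. The global step cannot start from the Clifford torus as in \cite{NS,HN1}. Instead it combines the spinorial Reilly formula \cite{HMZ}, the Fermi curve of a torus \cite{GS,Sch,Tai}, and Baernstein's star function \cite{Bae}.

\section{Strategy and main observations}\label{strategy}

Let $\Gamma=2\pi(\Z+(a+ib)\Z)$ and $T=\C/\Gamma$, with coordinate $x+iy$. The dual lattice $\Gamma^*$ has the basis $\mathbf e_1=(1,-a/b)$, $\mathbf e_2=(0,1/b)$. A conformal immersion into $S^3$ has metric $e^{2u}(dx^2+dy^2)$ and Hopf differential $Q=\frac12(\mathrm{II}_{xx}-\mathrm{II}_{yy})-i\,\mathrm{II}_{xy}$, with
\begin{equation}\label{GC}
\Delta u=|Q|^2e^{-2u}-(1+H^2)e^{2u},\qquad Q_{\bar z}=e^{2u}H_z .
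\end{equation}
Let $\Pi=(\Pi^1,\Pi^2)$ denote the conformal class of an immersion. Under a normal variation $\varphi$ it changes by $\delta\Pi(\varphi)=\frac1{2\pi^2}\int e^{-2u}(\Im Q,\Re Q)\varphi\,dx\,dy$. The Euler--Lagrange equation of $\W_{\alpha,\beta}=\W-\alpha\Pi^1-\beta\Pi^2$ is
\begin{equation}\label{EL}
\Delta H+2e^{-2u}|Q|^2H=\frac{e^{-2u}}{2\pi^2}(\alpha\Im Q+\beta\Re Q).
\end{equation}
We use the following known results.
\begin{itemize}
\item[(A)] \cite{KS2,LY} The function $\omega$ is continuous. Where $\omega<8\pi$, minimizers exist, are smooth embeddings and solve \eqref{EL}. Suppose tori in $\R^3$ have energy at most $8\pi-\delta$ and converging classes. Then, up to invariance, a subsequence has uniformly bounded conformal factors and converges weakly in $W^{2,2}$ to a conformal immersion. The limit has energy at least $\omega$ of its class, and is smooth if equality holds.
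\item[(B)] \cite{HHN1} A solution of \eqref{EL} with $\W<8\pi$ that is isothermic, i.e.\ at which $\delta\Pi$ is not onto, is one of the tori $f^b$ up to invariance.
\item[(C)] \cite[Theorem 2.10]{KS1} If $\int|A|^2<\varepsilon_0$ on the preimage of a ball $B_\varrho\subset\R^3$, then $|A|$ is bounded on the preimage of $B_{\varrho/2}$ in terms of $\varrho$ and the $L^2$-norm of the Willmore operator.
\end{itemize}

\subsection*{The tori $f^b$}
The family $f^b$ is smoothly continuous in $b$. Let $x$ be the rotation angle. Then $H$ and $Q\neq0$ are real constants, and $u=u(y)$. Put
\[
U=|Q|e^{-u},\qquad V=\sqrt{1+H^2}\,e^u,\qquad c=UV,\qquad\sigma=1-2QH .
\]
The torus $f^b$ solves \eqref{EL} with $\beta^b=2\pi^2(1-\sigma)$ and any $\alpha$. Decomposing the unit vector $(e^{ix},0)$ along $f$, $f_y$ and the normal gives the first of the identities
\begin{equation}\label{ode}
u'^2+U^2+V^2=\sigma,\qquad u''=U^2-V^2,\qquad U''+2U^3=\sigma U,\qquad V''+2V^3=\sigma V .
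\end{equation}
The others follow with \eqref{GC}. For $b\le\sqrt3$ we have $U^2=V^2=\sigma/2=(1+b^{-2})/4$. No $f^b$ with $b>1$ is minimal \cite{Bre}, so $0<\sigma<1$ for all $b>1$ by continuity.

Both $U$ and $V$ oscillate between $\eta_2-\eta_1$ and $\eta_2+\eta_1$, where $\sigma=2(\eta_1^2+\eta_2^2)$ and $c=\eta_2^2-\eta_1^2$. For $b\le\sqrt3$ we have $\eta_1=0$. For $b>\sqrt3$, $U$ is a Jacobi $\operatorname{dn}$-function of least period $\pi b$. From $Q^2=4(\eta_2^2-\frac14)(\frac14-\eta_1^2)$ and $\sigma<1$ we get
\begin{equation}\label{etas}
\eta_1<\tfrac12<\eta_2,\qquad\eta_1+\eta_2<1 .
\end{equation}
The profile curve has hyperbolic curvature $2U$. Hence $w(b)=4\pi^2bR_*^2$, where $R_*^2$ is the mean of $U^2$, and also of $V^2$.

Let $G_*(z)$, for $\Im z\ge0$, be the Floquet exponent of $\psi'=\left(\begin{smallmatrix}z&U\\-U&-z\end{smallmatrix}\right)\psi$. For $b\le\sqrt3$ it is $\sqrt{z^2-\eta_2^2}$. For $b>\sqrt3$ it is the classical one-gap exponent of the $\operatorname{dn}$-potential. In both cases
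\begin{equation}\label{Gstar}
G_*'(z)=\frac{z^2-h_0}{\sqrt{(z^2-\eta_1^2)(z^2-\eta_2^2)}},\qquad G_*(\eta_2)=0,\qquad G_*(z)=z-\frac{R_*^2}{2z}+O(z^{-3}),
\end{equation}
where $h_0\in[0,\eta_1^2]$ is fixed by $\int_0^{\eta_1}G_*'=0$. Thus $G_*$ is positive and increasing on $(\eta_2,\infty)$. On $[\eta_1,\eta_2]$ it is imaginary, with decreasing imaginary part. On $(0,\eta_1)$ we have $\Re G_*>0$ and $\Im G_*=1/b$. Moreover
\begin{equation}\label{closing}
\Im G_*\le 1/b\ \text{ on }\R,\qquad G_*(\tfrac12)=\tfrac{i}{2b}.
\end{equation}
For $b\le\sqrt3$ this is immediate. For $b>\sqrt3$, the system at $z=\frac12$ is the frame equation of the closed profile curve. So $2\pi b\Im G_*(\frac12)$ is a multiple of $\pi$, and it lies in $(0,2\pi)$.

\subsection*{The three steps}
Put $L_\alpha=\delta^2\W_{\alpha,\beta^b}(f^b)$. It preserves the \emph{modes} $\varphi=\varphi_m(y)e^{imx}$. We call mode $0$ rotational and its orthogonal complement non-rotational.

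\begin{The}\label{thmA}
Let $b>1$. There is $\alpha^b>0$ such that, modulo M\"obius fields:
\begin{enumerate}
\item On non-rotational variations, $L_\alpha$ is positive definite for $|\alpha|<\alpha^b$. There the kernel of $L_{\alpha^b}$ is a real $2$-plane $Z$ in the modes $\pm1$. For $b\le\sqrt3$ we have $\alpha^b=\pi^2(4/b+6/b^3)$, and $Z$ is spanned by the real and imaginary parts of $e^{i(x+2y/b)}$.
\item On rotational variations with $\delta\Pi^2=0$, $L_\alpha$ is independent of $\alpha$. It is non-degenerate for $b\ne\sqrt3$. For $b=\sqrt3$ its kernel $Z'$ is spanned by $\cos(2y/b)$ and $\sin(2y/b)$.
\end{enumerate}
\end{The}

\begin{The}\label{thmB}
Let $b_0>1$, and let $(a,b)$ be close to $(0,b_0)$ with $a>0$. Consider the solutions of \eqref{EL} of class $(a,b)$ that are smoothly close to $f^{b_0}$ and have $\alpha$ close to $\alpha^{b_0}$. Up to invariance, exactly one of them has least energy. This surface and its energy have the properties {\rm(2)--(4)} of Theorem \ref{main}.
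\end{The}

\begin{The}\label{thmC}
\begin{enumerate}
\item Every embedded torus of class $(a,b)$, $b>1$, has $\W\ge w(b)$. For $a=0$ equality holds only for $f^b$, up to invariance.
\item Let $f_n$ be minimizers in classes $(a_n,b_n)\to(0,b)$, with $a_n>0$ and $b>1$. Then $f_n\to f^b$ smoothly up to invariance, and the multipliers converge to $(\alpha^b,\beta^b)$.
\end{enumerate}
\end{The}

By (A), minimizers exist near every $(0,b_0)$. By Theorem \ref{thmC} they belong to the set considered in Theorem \ref{thmB}. Covering the ray $b>1$ by these neighborhoods proves Theorem \ref{main}.

\section{Stability properties of the penalized Willmore energy}\label{stability}

We prove Theorem \ref{thmA}. The reflection $x\mapsto-x$ changes the sign of $\alpha$, so assume $\Lambda:=\alpha/\pi^2\ge0$.

Let $\varphi$ have mode $m\ge1$. Then $\delta\Pi(\varphi)=0$, so adding a tangential field makes the variation conformal. Write $\dot Q=Q(A+iB)$ and
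\begin{equation}\label{h}
h=Q\dot H=\tfrac12Qe^{-2u}(\Delta+2U^2+2V^2)\varphi .
\end{equation}
Linearizing \eqref{EL} and the Codazzi equation gives
\begin{gather*}
QL_\alpha\varphi=\Delta h+U^2\big(2h+(1-\sigma)A-\tfrac\Lambda2B\big),\\
\Delta A=(U^{-2}h_x)_x-(U^{-2}h_y)_y,\qquad \Delta B=-(U^{-2}h_y)_x-(U^{-2}h_x)_y .
\end{gather*}
Hence $Q\Delta(U^{-2}L_\alpha\varphi)=\mathcal Bh$, where $\mathcal B$ is the self-adjoint operator of the form
\[
\int U^{-2}\Big(|\Delta h|^2-(1-\sigma)(|h_x|^2-|h_y|^2)-\Lambda\Re(h_x\bar h_y)\Big)-2|\nabla h|^2 .
\]
Substitute $h=Ug(y)e^{imx}$, so that $\Delta h=U\big(g''-2u'g'+(\sigma-m^2-2U^2)g\big)e^{imx}$. Integrating by parts and using \eqref{ode}, the form becomes $2\pi$ times
\begin{equation}\label{Bm}
\mathcal B_m(g)=\int_0^{2\pi b}|g''|^2+(2m^2+1+\sigma-6V^2)|g'|^2+(m^2-1)(m^2-\sigma+2V^2)|g|^2-m\Lambda\Im(g'\bar g).
\end{equation}

\subsection*{Homogeneous tori}
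Let $b\le\sqrt3$ and $\kappa=(m,n/b)\ne0$. The same computation shows that $L_\alpha$ multiplies $e^{i(mx+ny/b)}$ by a positive multiple of
\begin{equation}\label{symbol}
\big(|\kappa|^2-1-b^{-2}\big)\big(|\kappa|^4-m^2-n^2b^{-4}-\Lambda mn/b\big);
\end{equation}
compare \cite{KL}. The frequencies with $|m|,|n|\le1$ are M\"obius fields. For the others, both factors are positive at $\Lambda=0$, except that the first vanishes for $(m,n)=(0,\pm2)$, $b=\sqrt3$. For $m,n\ge1$ the second factor vanishes at
\[
\Lambda=\frac{2mn}b+\frac{bm(m^2-1)}n+\frac{n(n^2-1)}{mb^3}.
\]
If $(m,n)\ne(1,1)$, then $mn\ge2$ and $m(m^2-1)/n+n(n^2-1)/m\ge6$. Since $b>1$, the least value is $4/b+6/b^3$, attained only at $(1,2)$. This proves Theorem \ref{thmA} for $b\le\sqrt3$.

\subsection*{The first mode}
Put $P=3+\sigma-6V^2$ and $p(t)=t(t^2-\sigma t+c^2)$. For $\vartheta\in\R$ and $t=1+\vartheta^2$ define
\[
\Lambda(\vartheta)=4\vartheta^3+(6-2\sigma)\vartheta+4\sqrt{p(t)},\qquad
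\nu(\vartheta)=\vartheta+\frac1{2\pi b}\int_0^{2\pi b}\frac{\sqrt{p(t)}}{t-V^2}\,dy .
\]

\begin{Lem}\label{picard}
Let $b>1$. For each $n\ge1$ the equation $\nu(\vartheta_n)=n/b$ has exactly one solution. The numbers $\Lambda_n=\Lambda(\vartheta_n)$ satisfy $0<\Lambda_1<\Lambda_2<\dots$ and are continuous in $b$. For $\Lambda\geq0$, the kernel of $\mathcal B_1$ has dimension $2$ if $\Lambda$ is one of the $\Lambda_n$. Otherwise it consists of the constants.
\end{Lem}

\begin{proof}
By \eqref{ode}, $(-\partial_y^2-6V^2+4\sigma)V^2=2c^2>0$. Since $3+\sigma\ge4\sigma$, the operator $-\partial_y^2+P$ is positive. So modulo constants we have the eigenvalue problem of the definite form $\int|g''|^2+P|g'|^2$ against the compact form $\int\Im(g'\bar g)$. Its positive eigenvalues, counted with multiplicity, are continuous in $b$. Comparing the index of $\mathcal B_1$ with that of constant coefficient forms shows that the $n$-th one is $(n/b)^3+O(n)$.

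Every periodic solution of Picard's equation $g'''=Pg'-i\Lambda g$ lies in the kernel. Let
\[
\ell=\sqrt{t-V^2}\,\exp\Big(i\int\frac{\sqrt{p(t)}}{t-V^2}\,dy\Big).
\]
From $((V^2)')^2=-4p(V^2)$ we get $\ell''=(\sigma-t-2V^2)\ell$ and $(V^2-t)\ell'=(VV'-i\sqrt{p(t)})\ell$. These two identities show that $g=e^{i\vartheta y}\ell$ solves Picard's equation with $\Lambda=\Lambda(\vartheta)$. It is periodic when $b\nu(\vartheta)\in\Z$.

Write $s=\vartheta^2$ and $p(1+s)=s^3+e_1s^2+e_2s+e_3$. Then $e_1=3-\sigma$, $0<e_2\le e_1<3$, and
\[
C:=e_2-\tfrac14e_1^2=\tfrac14(1-\sigma)(3+\sigma)+c^2=e_3-\tfrac14(1-\sigma)^2\in(0,e_3].
\]
We have $\Lambda'/4=3s+e_1/2+\vartheta p'/\sqrt p$. This is positive, because
\[
(3s+\tfrac12e_1)^2p-sp'^2=3Cs^3+(9e_3-e_1C)s^2+(3e_1e_3-e_2C)s+\tfrac14e_1^2e_3>0 .
\]
As $\vartheta\to-\infty$, both $\Lambda$ and $\nu$ tend to $0$. As $\vartheta\to+\infty$, $\nu\to\infty$ and $\Lambda=\nu^3+O(\nu)$. Taking the least solution $\vartheta_n$ for each $n$, we obtain strictly increasing positive eigenvalues $\Lambda_n=(n/b)^3+O(n)$. By the asymptotics above they exhaust the positive spectrum. So they are simple and $\vartheta_n$ is unique.
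\end{proof}

The stabilizer of $f^b$ acts faithfully on $T$ by conformal maps, so its Lie algebra is abelian. Hence the M\"obius fields of mode $1$ have normal parts spanning a space of complex dimension $3$. The map $\varphi\mapsto h$ has a kernel of dimension at most $2$ in this mode. So, modulo M\"obius fields, the kernel of $L_\alpha$ in mode $1$ has dimension at most $1$, and is trivial unless $\Lambda\in\{\Lambda_n\}$.

In particular $L_0$ is non-degenerate in mode $1$ for all $b>1$. By continuity from the homogeneous tori it is positive there. The first positive $\alpha$ at which $L_\alpha$ degenerates in mode $1$ is then continuous in $b$, and lies in $\{\pi^2\Lambda_n\}$. For $b\le\sqrt3$ it equals $\pi^2\Lambda_2$ by \eqref{symbol}. Hence it equals $\alpha^b:=\pi^2\Lambda_2$ for all $b>1$. At negative $\alpha$, degeneracy in mode $1$ can occur only at $-\alpha^b$ or beyond, by the reflection $y\mapsto-y$.

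\subsection*{Higher modes}
Let $b\ge\sqrt3$ and $m\ge2$. The function $P$ has period $\pi b$ and mean at most $4$. Min-max with $e^{iy/b}$ and $e^{2iy/b}$ gives $\Lambda_2\le8/b^3+8/b<4\sqrt3$. Since $V^2\le\sigma<1$, the coefficients of $|g'|^2$ and $|g|^2$ in \eqref{Bm} are at least $2m^2-4$ and $(m^2-1)^2$. For real $\nu$,
\[
\nu^4+(2m^2-4)\nu^2+(m^2-1)^2\ge(2m^2-2)\nu^2+m^2(m^2-2)\ge4\sqrt3\,m|\nu| .
\]
So $\mathcal B_m>0$ for $|\Lambda|\le\Lambda_2$. The map $\varphi\mapsto h$ is injective since $2U^2+2V^2<2$. Thus $L_\alpha$ has no kernel in mode $m$ for $|\alpha|\le\alpha^b$, and it is positive by continuity in $b$.

\subsection*{The rotational mode}
We have $\Pi^1=0$ on tori of revolution. For them \eqref{EL} reads $U''+2U^3=\sigma U$, where $2U$ is the hyperbolic curvature of the profile curve and $\sigma=1-\beta/2\pi^2$. Let $b>\sqrt3$. The nearby solutions are $U=d\operatorname{dn}(d(y-y_0),k)$ with $0<k<1$. So a kernel element is given by a variation of $(d,k,y_0)$.

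This variation preserves the period $2K(k)/d$. It also preserves the energy, a multiple of $dE(k)$, because $\delta\W=\beta^b\delta\Pi^2=0$. Here $K$ and $E$ are the complete elliptic integrals. Now
\[
\frac{d(KE)}{dk}=\frac{E^2-(1-k^2)K^2}{k(1-k^2)}>0,
\]
since $E/K$ is the mean of $\operatorname{dn}^2$ and $\operatorname{dn}(s)\operatorname{dn}(s+K)=\sqrt{1-k^2}$. So only $y_0$ varies, and the variation is a M\"obius field. This completes the proof of Theorem \ref{thmA}. \qed

\section{A classification of constrained Willmore tori near $f^b$}\label{class}

We prove Theorem \ref{thmB}.

\subsection*{Step (1): Reduction to finite dimensions}
Let $\mathcal G$ be the identity component of the stabilizer of $f^{b_0}$. It consists of isometries. They induce all translations of $T$ if $b_0\le\sqrt3$, and the translations in $x$ otherwise.

By the implicit function theorem, each nearby torus is M\"obius equivalent to the normal graph of a function orthogonal to the M\"obius fields. Such a graph solves \eqref{EL} as soon as it is critical among these graphs. Since $\delta\Pi^2\ne0$, the graphs are parametrized analytically and $\mathcal G$-equivariantly by pairs $(b,\psi)$. Here $b=\Pi^2$, and $\psi\in C^{4,1/2}$ is orthogonal to the M\"obius fields with $\delta\Pi^2(\psi)=0$.

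The solutions of \eqref{EL} are the critical points in $\psi$ of $\W-\alpha\Pi^1$. The Hessian at $f^{b_0}$ is $L_\alpha$, which is Fredholm of index $0$. At $\alpha^{b_0}$ its kernel is $Z\cong\C$, or $Z\oplus Z'\cong\C^2$ if $b_0=\sqrt3$. The group $\mathcal G$ rotates these planes independently. So the Lyapunov--Schmidt reduction gives an analytic function $F(\alpha,b,r,s)$, where $r$ and $s$ are the squared norms of the components in $Z$ and $Z'$. The variable $s$ is absent if $b_0\ne\sqrt3$.

On the reduced surfaces $F_\alpha=-\Pi^1$. This vanishes for $r=0$, where the surfaces are rotational. At the base point we therefore have $F_r=F_{\alpha\alpha}=0$. There also $F_{\alpha r}<0$, because $\alpha^{b_0}\delta^2\Pi^1=L_0>0$ on $Z$. Hence the system
\[
F_r=0,\qquad F_\alpha=-a
\]
has a unique analytic solution $(\alpha,r)$ in terms of $(a,b,s)$, and $r$ has the sign of $a$. Put $\Omega(a,b,s)=F+\alpha a$. For $a,s\geq0$ this is the energy of a surface of class $(a,b)$, and $\Omega_a=\alpha$, $\Omega_s=F_s$.

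A solution with $a>0$ has $r>0$, so it satisfies the system. If $b_0\ne\sqrt3$, it is therefore unique up to $\mathcal G$. Its energy $\Omega$ is analytic, with $\Omega(0,b)=w(b)$ and $\Omega_a(0,b)=\alpha^b$. If $b_0=\sqrt3$, the remaining condition is $s=0$ or $\Omega_s=0$.

\subsection*{Step (2): The transition at $\sqrt3$}
Write $\Omega_s=c_2a-c_1(b-\sqrt3)+c_3s+\dots$. By \eqref{symbol}, $c_1>0$. We find the other coefficients from the Delaunay tori, which are the solutions with $a=0$ and $s>0$.

As $\eta_1\to0$ we have $h_0=\eta_1^2/2+O(\eta_1^4)$. So \eqref{Gstar} and \eqref{closing} give
\[
\eta_2^2=\tfrac14(1+b^{-2})+O(\eta_1^4),\qquad R_*^2=\eta_2^2+O(\eta_1^4).
\]
The period $\pi b$ of $U$ is $\pi$ divided by the arithmetic-geometric mean of $\eta_2\pm\eta_1$. Thus $b^{-2}=\eta_2^2-\eta_1^2/2+O(\eta_1^4)$. Up to $o(\eta_1^2)$ it follows that
\begin{equation}\label{near3}
b-\sqrt3=\sqrt3\,\eta_1^2,\qquad\beta^b-\pi^2(1-b^{-2})=-4\pi^2\eta_1^2 .
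\end{equation}

To the same order, $P$ has mean $2-b^{-2}+2\eta_1^2$. Its first Fourier coefficient, at frequency $\nu=2/b$, has squared modulus $36\eta_1^2\eta_2^2\sim12\eta_1^2$. At $b=\sqrt3$, the unperturbed Picard equation has the eigenvalues $3\nu$ and $14\nu$ at the frequencies $\nu$ and $2\nu$. Second order perturbation theory gives
\[
\frac{\alpha^b}{\pi^2}-\Big(\frac4b+\frac6{b^3}\Big)=2\eta_1^2\nu+\frac{12\eta_1^2\cdot2\nu^2}{3\nu-14\nu}+o(\eta_1^2)=-\frac{4\eta_1^2}{11\sqrt3}+o(\eta_1^2).
\]

On the other hand $\beta^b=\Omega_b(0,b,s)$ and $\alpha^b=\Omega_a(0,b,s)$, while $s=0$ gives the homogeneous values. Therefore
\[
c_1s\sim4\pi^2\eta_1^2,\qquad c_2s\sim-\frac{4\pi^2\eta_1^2}{11\sqrt3}.
\]
The equation $\Omega_s=0$ and \eqref{near3} now give $c_3>0$, and we have $c_2/c_1=-1/(11\sqrt3)$.

So $\Omega$ is strictly convex in $s$ and has a unique minimum over small $s\ge0$. Define $b_*(a)$ by $\Omega_s(a,b_*(a),0)=0$; it has the stated expansion. The minimum is at $s=0$ for $b\le b_*(a)$. For $b>b_*(a)$ it is at the positive analytic solution of $\Omega_s=0$. This proves uniqueness and property (3).

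\subsection*{Step (3): Symmetries}
Suppose $b_0<\sqrt3$, or $b_0=\sqrt3$ and $s=0$. The circle in $\mathcal G$ that preserves $x+2y/b_0$ fixes $Z$, and hence the solution. This is $(1,2)$-equivariance.

In the other cases no circle in $\mathcal G$ fixes the kernel component. Let $X=X_1+X_2$ be a M\"obius field tangent to the graph of $\varphi$, with $X_1$ in the Lie algebra of $\mathcal G$ and $X_2$ in a fixed complement. The field $X_1$ preserves orthogonality to the M\"obius fields. So projecting onto those gives $|X_2|\le C\|\varphi\|_{C^1}|X_2|$. Hence $X_2=0$, and then $X_1=0$. This proves property (2).

\subsection*{Step (4): The energy of the equivariant tori}
Let $1<b<\sqrt3$. We first construct the solutions by quadrature; compare \cite{HN2}. Let $N=n_0+2n_1\varrho+n_2\varrho^2$, and let $\varrho(y)$, $\phi_1(y)$, $\phi_2(y)$ solve
\[
\varrho'^2=(\varrho^2-1)(4-\varrho^2)-N^2,\qquad\phi_1'=\frac N{\varrho^2-1},\qquad\phi_2'=\frac{2N}{4-\varrho^2}.
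\]
In these new coordinates,
\[
f=\tfrac1{\sqrt3}\big(\sqrt{\varrho^2-1}\,e^{i(2x+\phi_1)},\ \sqrt{4-\varrho^2}\,e^{i(-x+\phi_2)}\big)
\]
is conformal with $e^u=\varrho$, $\mathrm{II}_{xx}=N$ and $\mathrm{II}_{xy}=\pm2$. The Codazzi equation gives $H=n_2+n_1/\varrho$ and $\Re Q=n_0+n_1\varrho$. On the left side of \eqref{EL} the terms in $\varrho^0$ and $\varrho^{-3}$ cancel, leaving a combination of $\varrho^{-1}$ and $\varrho^{-2}$. So \eqref{EL} holds with unique multipliers whenever $n_1\ne0$.

Choose $N$, with $N(\varrho_0)>0$, so that the quartic $\varrho'^2$ has a maximum $\varepsilon^2$ at $\varrho_0\in(1,2)$, with second derivative $-2k_0^2$. The surface closes up if $\phi_1+2\phi_2$ advances by $2\pi$ in one period of $\varrho$. At $\varepsilon=0$ the advance is $6\pi\varrho_0^2/(k_0N(\varrho_0))$. So the implicit function theorem determines $k_0(\varrho_0,\varepsilon)$.

We obtain tori that deform the homogeneous ones in the direction $Z$. By \eqref{h}, $\dot H\ne0$ in this direction, so $n_1\ne0$ at $\varepsilon=0$. Thus the multipliers converge, and $\alpha\to\alpha^b$ by \eqref{symbol}. These tori are therefore the solutions of Step (1), and $a$ is comparable to $\varepsilon^2$.

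The left and right invariant frames of $S^3$ give non-zero solutions of the Dirac equations with potentials $q=(H\pm i)e^u$ \cite{Tai}. Here $q=e^{i\theta}(\rho+i\mu)$ with constants $\theta,\mu$ and
\[
\rho=\sqrt{1+n_2^2}\,\varrho+n_1n_2/\sqrt{1+n_2^2}.
\]
The function $\rho'^2+\rho^4$ is a quadratic polynomial in $\rho$. After removing $\theta$, a solution with frequency $k$ along the orbits satisfies $\psi'=(-k\sigma_3+i\mu\sigma_1+i\rho\sigma_2)\psi$, with the Pauli matrices $\sigma_j$. Differentiating once more gives the Hill equation
\[
-\chi''+\mathcal V\chi=(R^2-k^2)\chi,\qquad\mathcal V=R^2-|q|^2+i\rho' ,
\]
where $R^2$ is the mean of $|q|^2$. The opposite sign of $i\rho'$ corresponds to a reflection of $y$. The potential $\mathcal V$ has mean zero and solves $\mathcal V''=3\mathcal V^2+C_1\mathcal V+C_2$.

Rescale its period to $\pi$. Its Fourier coefficients then satisfy $v_{\pm1}=O(\varepsilon)$ and $v_{\pm2}=-v_{\pm1}^2/4+O(\varepsilon^4)$. At quasi-momentum $p\in(-1,1)$, let the eigenvalue near $p^2$ be $p^2+e(p)$. With $v=v_1v_{-1}$ and $d_j=-4j(p+j)$, the Rayleigh--Schr\"odinger series reads
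\[
e=v\sum_\pm\frac1{d_{\pm1}}+v^2\Big[\sum_\pm\frac1{d_{\pm2}}\Big(\frac1{d_{\pm1}}-\frac14\Big)^2-\frac1{2d_1d_{-1}}-\sum_\pm\frac1{d_{\pm1}}\sum_\pm\frac1{d_{\pm1}^2}\Big]+O(\varepsilon^6).
\]
With $M=-v/2-v^2/32$ and $\upsilon=(1-p^2)^{-1}$, this simplifies to
\begin{equation}\label{disp}
e(p)=M\upsilon+M^2\big(\tfrac12\upsilon^3-\tfrac38\upsilon^2\big)+O(a^3).
\end{equation}

Return to the coordinates of $T$, where $\W=4\pi^2bR^2$ and $q$ has the basic frequency $\kappa=\mathbf e_1+2\mathbf e_2$. By continuity from the homogeneous torus, the two spinors have frequencies in $\frac12(\mathbf e_1\pm\mathbf e_2)+\Z\kappa$. Put $S=b^2|\kappa|^2=b^2+(2-a)^2$. The quasi-momenta are $p_+=1-(2-a)/S$ and $p_-=1-3(2-a)/S$, and
\[
b\,\W/\pi^2=b^2+(1\mp a)^2+S\,e(p_\pm).
\]
Eliminating $M$ from these two equations by \eqref{disp} gives
\[
\frac{b\,\W}{\pi^2}=b^2+(1+a)^2+\frac{4a\upsilon_-}{\upsilon_+-\upsilon_-}-\frac{16a^2\upsilon_+\upsilon_-}{S(\upsilon_+-\upsilon_-)^2}\Big(\frac{\upsilon_++\upsilon_-}2-\frac38\Big)+O(a^3).
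\]
Here
\[
\frac{4\upsilon_-}{\upsilon_+-\upsilon_-}=\frac{2b^2+(2-a)(3-2a)}{b^2-a(2-a)},\qquad
\upsilon_+|_{a=0}=\frac{(b^2+4)^2}{4(b^2+3)},\qquad\upsilon_-|_{a=0}=\frac{(b^2+4)^2}{12(b^2+1)} .
\]
Inserting these values gives \eqref{expansion}.

The coefficient of $a^2$ in \eqref{expansion} is negative for $b\geq1$. By continuity $\Omega_{aa}<0$ near $(0,\sqrt3,0)$ as well, so $\min_s\Omega$ is strictly concave in $a$ there. This proves property (4) and completes the proof of Theorem \ref{thmB}. \qed

\section{Reduction of the global problem to the local one}\label{global}

We prove Theorem \ref{thmC}. In Steps (1)--(5), $f\colon T\to\R^3$ is a smooth conformal embedding and $b>1$. Put $q=He^u$, with the Euclidean $H$ and $u$. Let $R^2$ be the mean of $q^2$, so that $\W(f)=4\pi^2bR^2$. For $k\in\C^2$ put $k_\pm=k_1\pm ik_2$. On $\Gamma$-periodic $\C^2$-valued functions define
\[
D(k)=\begin{pmatrix}-q&(k-i\nabla)_-\\(k-i\nabla)_+&-q\end{pmatrix}.
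\]

\subsection*{Step (1): Signs of the Dirac eigenvalues}

\begin{Lem}\label{signs}
There are continuous functions $\dots\le E_0\le E_1\le\dots$ on $\R^2/\Gamma^*$ such that $\dim\ker D(k)=\#\{j:E_j(k)=0\}$. There are also a point $k^0\in\frac12\Gamma^*$ and closed geodesics $C_\pm$ through $k^0$, of different slopes, with
\[
E_0>0\ \text{ on }C_+\setminus\{k^0\},\qquad E_1<0\ \text{ on }C_-\setminus\{k^0\}.
\]
If $k_1$ is constant on $C_+$ or on $C_-$, then $k^0_1\equiv\frac12\pmod 1$.
\end{Lem}

\begin{proof}
Let $\Omega_+$ and $\Omega_-$ be the bounded and unbounded sides of $f(T)$. For $\theta\in\R^2=H^1(T;\R)$, let $\mathcal D_\theta$ be the Dirac operator of the induced metric and spin structure, twisted by $d+i\theta$, minus $H$. By conformal covariance $\ker\mathcal D_\theta\cong\ker D(k^0+\theta)$, where $k^0$ encodes the spin structure.

Let $E_j$ be the eigenvalues of $\mathcal D_\theta$, ordered and continuously labelled. The quaternionic structure makes them even in $\theta$. Translation by $\kappa\in\Gamma^*$ can only shift the labels, and evaluating at $\theta=\pm\kappa/2$ shows that the shift is zero.

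By Mayer--Vietoris, the images $L_\pm$ of $H^1(\Omega_\pm;\R)$ are distinct rational lines. Put $C_\pm=k^0+L_\pm$. For $\theta\in L_\pm$, extend the flat connection to $\Omega_\pm$, trivially near infinity. Let $\Psi$ be a harmonic spinor on $\Omega_\pm$. On $\Omega_-$ assume that $\Psi$ is a constant plus $O(|x|^{-2})$. Integrating the Weitzenb\"ock formula as in \cite{HMZ} gives
\begin{equation}\label{reilly}
\pm\int_T\langle\mathcal D_\theta\Psi,\Psi\rangle\,dA=\int_{\Omega_\pm}|\nabla\Psi|^2 .
\end{equation}
The boundary term at infinity vanishes because $\nabla\Psi=O(|x|^{-3})$.

Compactify $\R^3$ conformally, leaving the metric unchanged near $\overline\Omega_+$. Harmonic spinors of order $|x|^{-2}$ then correspond to those regular at $\infty$. Let $B_j$ be the closed span of the eigenspinors with label less than $j$. Impose the condition $B_j$ on $\Omega_+$ and $B_j^\perp$ on $\Omega_-\cup\{\infty\}$.

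These are generalized Atiyah--Patodi--Singer problems, and we use three facts from \cite[\S8]{BB}. They are Fredholm, with index independent of $\theta\in L_\pm$. The index changes by $\pm1$ when $j$ increases by $1$. At $\theta=0$ the two indices add up to the index of the Dirac operator on $S^3$, which is $0$.

Fix the labels so that the indices are $j$ and $-j$. Allowing a constant term at infinity raises the second index to $2-j$. So for $j=1$ both problems have non-zero solutions. If $\theta\notin\Gamma^*$ there are no parallel spinors, and \eqref{reilly} gives $E_0>0$ on $C_+$ and $E_1<0$ on $C_-$.

Finally, suppose $k_1$ is constant on $C_\pm$. Then the $x$-circle bounds an oriented surface in $\Omega_\pm$. So it carries the bounding spin structure, which is the antiperiodic one.
\end{proof}

\subsection*{Step (2): The Fermi curve}
The family $D(k)$ is holomorphic and Fredholm of index $0$. Local Schur complements define a divisor in $\C^2/\Gamma^*$, the Fermi curve. By the \emph{zeros over $\zeta$} we mean its points $k_2\in\C/b^{-1}\Z$ on the line $k_1=\zeta$, counted with multiplicity. The multiplicity is at least $\dim\ker D(k)$.

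Taking adjoints shows that the divisor is invariant under $k\mapsto\bar k$. The quaternionic structure shows that it is invariant under $k\mapsto-\bar k$. A zero fixed by the latter involution has even multiplicity. Indeed, along the imaginary direction through it the Schur complement is quaternionic linear, so its determinant is non-negative.

The following asymptotics are of a standard type; compare \cite{Sch,Tai}.

\begin{Lem}\label{asym}
Outside a compact subset of $\C^2/\Gamma^*$, the zeros over $\zeta$ correspond bijectively to the pairs $(n,\pm)$, $n\in\Z$, with $|\zeta+n|$ large. They are
\begin{equation}\label{zeros}
k_2=\frac{na}b\pm i\Big(z-\frac{R^2}{2z}\Big)+O(|z|^{-2}),\qquad z=\zeta+n .
\end{equation}
\end{Lem}

\begin{proof}
Let $r=|\Im k|$ be large. Choose $\kappa^\pm\in\Gamma^*$ minimizing $|(k+\kappa^\pm)_\pm|$, and put $k^\pm=k+\kappa^\pm$. Then $|\kappa^+-\kappa^-|=2r+O(1)$. Let $\chi_\pm$ be the exponential of frequency $\kappa^\pm$, and let $K_\pm$ be the inverse of $(k-i\nabla)_\pm$ on its complement. The symbol of $K_\pm$ is $O((1+|\kappa-\kappa^\pm|)^{-1})$.

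Since $q$ is smooth, $K_\mp qK_\pm$, $K_\mp q\chi_\pm$ and $K_\mp^*q\chi_\pm$ have norm $O(r^{-1})$. So the Neumann series for the Schur complement on $\chi_\pm$ converges. Its terms of degree at least $3$ in $q$ are $O(r^{-2})$, and the linear term decays rapidly. The quadratic term is diagonal, with entries
\[
\sum_\kappa\frac{|\hat q(\kappa)|^2}{(k^\pm+\kappa)_\mp}=\frac{R^2}{k^\pm_\mp}+O(r^{-2}),
\]
where the sum omits $\kappa=\kappa^\mp-\kappa^\pm$. Up to sign, the determinant is therefore
\[
\big(k^+_+-R^2/k^+_-+O(r^{-2})\big)\big(k^-_--R^2/k^-_++O(r^{-2})\big)+O(r^{-4}).
\]
Rouch\'e's theorem gives the claim.
\end{proof}

The estimates are uniform along the homotopy $sq$, $0\le s\le1$. So the finitely many remaining zeros are as many as the remaining labels. We can therefore order the zeros $k^{(j)}(\zeta)$, $j\in\Z$, by their imaginary parts $\gamma_j(\zeta)$, with the following normalization. For $\zeta=\xi+it$ with $0\le\xi\le\frac12$, put $X_{2n}=n+\xi$ and $X_{2n-1}=n-\xi$. Then
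\[
\gamma_j(\zeta)=\Re\Big(z-\frac{R^2}{2z}\Big)+O(|z|^{-2}),\qquad z=X_j+it .
\]
The $\gamma_j$ are locally H\"older continuous, being imaginary parts of roots of Weierstrass polynomials. They satisfy
\[
\gamma_j(\zeta+1)=\gamma_j(-\bar\zeta)=\gamma_j(\zeta)=-\gamma_{-1-j}(\bar\zeta).
\]
On the lines $\xi=0$ and $\xi=\frac12$ each value occurs an even number of times. By the asymptotics, $\gamma_{2n-1}=\gamma_{2n}$ on the first line and $\gamma_{2n}=\gamma_{2n+1}$ on the second. Hence
\[
v(X_j+it):=\gamma_j(\xi+it)
\]
defines an odd, locally H\"older continuous function on $\C$. It satisfies $v=\Re(z-R^2/2z)+O(|z|^{-2})$, and $v\ge0$ on $[0,\infty)$.

\subsection*{Step (3): A subharmonic function}
With $c_N=\sum_{n=1}^N(2n-R^2/n)$, define
\[
S_j=\lim_{N\to\infty}\Big(\sum_{i=j}^{2N}\gamma_i-c_N\Big),\qquad
\Phi(X+it)=\frac{X^2}2+\lim_{N\to\infty}\Big(\int_X^{N+1/2}v(s+it)\,ds-\frac{c_N}2\Big).
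\]
Both limits are locally uniform, and $\Phi=O(\log(2+|z|))$.

Where $\gamma_{2N}<\gamma_{2N+1}$, the partial sum is locally a maximum of sums of imaginary parts of roots, so it is subharmonic. Hence $S_j$ is subharmonic for $|\xi|<\frac12$. Summing only up to $2N-1$ shows that $\tilde S_j=S_j-\operatorname{dist}(\xi,\Z)$ is subharmonic for $0<\xi<1$.

For $X=n\pm s$ with $0<s<\frac12$, the definitions give
\begin{equation}\label{star}
\Phi(X+it)=\frac12\int_{-s}^sS_{2n\pm1}(\xi+it)\,d\xi+\frac12\int_s^{1-s}\tilde S_{2n}(\xi+it)\,d\xi+(\text{affine in }X).
\end{equation}
As in \cite{Bae}, the Laplacian of such an integral over a symmetric interval is the integral of the Laplacian. So $\Phi$ is subharmonic in these strips. Since $\Phi_X=X-v$ is continuous, it is subharmonic on $\C$.

For $\Im z>0$ put
\[
G(z)=z+\frac1{\pi i}\int_\R\frac{v(s)-s}{s-z}\,ds .
\]
Then $G-z$ lies in the Hardy space $H^2$. The function $G$ is locally H\"older continuous up to $\R$, where $\Re G=v$. Also $G(-\bar z)=-\overline{G(z)}$, and $G(iY)=iY+iR^2/2Y+o(1/Y)$ as $Y\to\infty$.

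Let $\tilde\Phi$ be the real part of a primitive of $z-G$, normalized to equal $\Phi$ on $\R$. It grows sublinearly. By Phragm\'en--Lindel\"of, $\Phi(X\pm it)\le\tilde\Phi(X+it)$ for $t>0$. Hence
\begin{equation}\label{oneside}
\limsup_{t\downarrow0}\frac{\Phi(X\pm it)-\Phi(X)}t\le\Im G(X).
\end{equation}
Testing $\Delta\Phi$ against $\phi(X)(\varepsilon-|t|)_+$ and letting $\varepsilon\to0$ shows that
\begin{equation}\label{riesz}
0\le\Delta\Phi|_\R\le2\Im G\,dX .
\end{equation}

Except at finitely many $\xi\in(0,\frac12)$, the real zeros over $\xi$ extend holomorphically and stay real along the real axis. Let there be $2n$ of them, with slopes $s_i=dk_2/dk_1$. Their labels are $-n,\dots,n-1$, and their imaginary parts over $\xi+it$ are $s_it+O(t^2)$. So for $j=0,1$ the jump $J_j(\xi)$ of $\partial_tS_j$ across the axis is the sum of the $(n-j)_+$ largest slopes minus the sum of the $(n-j)_+$ smallest. By \eqref{star} and \eqref{riesz},
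\begin{equation}\label{flux}
2\Im G(X)\ge\int_0^XJ_1+\int_X^{1/2}J_0\qquad(0\le X\le\tfrac12).
\end{equation}

\subsection*{Step (4): The lower bound}
We may assume $\W(f)<8\pi$.

Suppose first that $E_0$ and $E_1$ both change sign on the circle $k_1=\xi$ for almost every $\xi\in(0,\frac12)$. Then $\gamma_0=\gamma_1=0$ there, so $v=0$ on $[-1,1]$. The function $(G-\sqrt{z^2-1})z/\sqrt{z^2-1}$ is the Poisson integral of its boundary values, and these have non-negative imaginary part. Evaluating at $iY$, $Y\to\infty$, gives $R^2\ge1$. Then $\W\ge4\pi^2b>8\pi$, so this case does not occur.

By Lemma \ref{signs}, one of $C_\pm$ is therefore the circle $k_1=\frac12$. Replacing $(E_0,E_1)$ by $(-E_1,-E_0)$ if necessary, assume it is $C_+$. Every other circle $k_1=\xi$ then contains a point of $C_-$, where $E_0\le E_1<0$.

Let $\ell_j(\xi)$ be the length of $\{k_2:E_j(\xi,k_2)>0\}$. The functions $\ell_0\le\ell_1$ are continuous and piecewise analytic, and both equal $1/b$ at $\xi=\frac12$. By the previous case, $\ell_0$ has a zero in $(0,\frac12)$.

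Each $\ell_j'$ is a sum of slopes with equally many plus and minus signs. If $E_0$ changes sign, then so does $E_1$, which uses at least two of the real zeros. Hence
\[
J_1\ge|\ell_0'|,\qquad J_0\ge|\ell_0'|+|\ell_1'| .
\]
Let $\xi_0$ be the largest zero of $\ell_1$ in $[0,\frac12)$, or $0$ if there is none. Using \eqref{flux} we obtain
\begin{equation}\label{cons}
v=0\ \text{on }(\xi_0,\tfrac12),\qquad\Im G\ge\frac1b\ \text{on }(0,\xi_0),\qquad\delta:=\Im G(\tfrac12)-\frac1{2b}\ge0 .
\end{equation}

Put $\Theta=(G-G_*)\lambda$, where
\[
\lambda(z)=\frac{\sqrt{(z^2-\xi_0^2)(z^2-\eta_2^2)}}{z^2-\frac14},\qquad\lambda(\infty)=1 .
\]
On the positive real axis,
\[
\frac{\Im\Theta}{|\lambda|}=\begin{cases}\Im G-\Im G_*&\text{on }(0,\xi_0),\\ \Re G_*&\text{on }(\xi_0,\frac12),\\ v&\text{on }(\frac12,\eta_2),\\ \Im G&\text{on }(\eta_2,\infty).\end{cases}
\]
All four values are non-negative, by \eqref{closing}, \eqref{riesz} and \eqref{cons}. The same holds on the negative axis by symmetry.

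Let $c_0=\sqrt{(\frac14-\xi_0^2)(\eta_2^2-\frac14)}$. By H\"older continuity,
\[
\Theta+c_0\delta\Big(\frac1{z-1/2}+\frac1{z+1/2}\Big)
\]
has only integrable singularities. It is the Poisson integral of its boundary values, so its imaginary part is non-negative. Evaluating at $iY$, $Y\to\infty$, gives
\begin{equation}\label{bound}
R^2-R_*^2\ge4c_0\delta\ge0 .
\end{equation}
This proves $\W(f)\ge w(b)$. If equality holds, then $\Theta\equiv0$, that is, $G=G_*$.

\subsection*{Step (5): The case of equality}
Let $a=0$ and $G=G_*$. Then $f$ is a minimizer and solves \eqref{EL}. By (B) it suffices to show that $\delta\Pi(f)$ is not onto.

Suppose it is onto. Then $f$ lies in a smooth family $f_a$ of embeddings of class $(a,b)$. By Step (4), $\W(f_a)$ is minimal at $a=0$, so $\W(f_a)=w(b)+O(a^2)$. We show that $\delta\ge|a|/2b$ for $f_a$, with $c_0$ bounded below. This contradicts \eqref{bound}.

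\emph{The zeros for $a=0$.} We have $\Phi(X\pm it)=\tilde\Phi(X+it)$. Otherwise Hopf's lemma would improve \eqref{riesz} near $\frac12$ and give $\delta>0$. So $v=\Re G_*$ on $\C$, with $G_*$ extended by reflection. The zeros over $\zeta$ are then $\pm iG_*(\zeta+n)$ up to real constants, and these constants vanish by analytic continuation and \eqref{zeros}. In particular $k^0\equiv\frac12(\mathbf e_1+\mathbf e_2)$, and the same holds for $f_a$.

Put $\xi_1=1-\eta_2$. By \eqref{etas} and \eqref{cons}, $\xi_0\le\eta_1<\xi_1<\frac12$. On the real axis the following holds.
\begin{itemize}
\item We have $\gamma_2>0$ on $[0,\frac12]$, so there are at most four real zeros.
\item We have $\gamma_0<\gamma_1$ on $[0,\xi_1)$. This is clear for $\xi\ge\eta_1$. For $\xi<\eta_1$, formula \eqref{Gstar} gives $-G_*'(\eta_1-s)<G_*'(\eta_2+s)$ for $0<s<\eta_1$. Hence $\Re G_*(\xi)<G_*(\eta_1+\eta_2-\xi)<G_*(1-\xi)$.
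\item At $\xi_1$ the zeros $\pm iG_*(1-\xi)$ become real through a simple zero of their discriminant. The other two real zeros are simple there.
\item We have $\ell_0(\xi_1)=0$ and $\ell_0>0$ on $(\xi_1,\frac12]$. Indeed, $\delta=0$ forces $\ell_0$ to be monotone with $|\ell_0'|=J_1$, and $J_1>0$ on $(\xi_1,\frac12)$.
\end{itemize}

\emph{The zeros for small $a$.} By continuity this picture persists, with $\xi_1$ slightly moved. Also $\ell_1>0$ on $[\xi_1,\frac12]$, so $c_0$ stays bounded below. For $\xi_1<\xi<\frac12$ the four real zeros are the endpoints of the two nested intervals $\{E_0>0\}$ and $\{E_1>0\}$.

We continue the zero $k^{(1)}$ past $\xi_1$ in two ways: as the upper or the lower endpoint $k^\pm$ of $\{E_0>0\}$. Both are continuous and end at $k^0_2$. Their total increments differ by $\ell_0(\frac12)=1/b$.

Consider the renormalized sum of $k^\pm$ and all $k^{(j)}$ with $j\ge2$. Let $I^\pm$ be the increment of its real part along $[0,\frac12]$. Near a generic real $\xi$, $S_1$ is at least the imaginary part of this holomorphic sum, with equality on the axis. Moreover $\Phi(\frac12+it)=\frac18+\int_0^{1/2}S_1(\xi+it)\,d\xi$. At the finitely many branch points the derivatives of the zeros have integrable singularities, so we may differentiate under the integral. The Cauchy--Riemann equations and \eqref{oneside}, applied with both signs, give
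\[
\Im G(\tfrac12)\ge\max(|I^+|,|I^-|),\qquad I^+-I^-=1/b .
\]

We compute $I^\pm$ modulo $1/b$. Fix $\xi_2\in(0,\xi_1)$. Use the partial sums up to $2N$ on $[0,\xi_2]$ and up to $2N-1$ on $[\xi_2,\frac12]$, so that they are continuous. There are three contributions.
\begin{itemize}
\item Over $\xi=0$, the zeros with labels $1,\dots,2N$ are paired by $k_2\mapsto-\bar k_2$. Their real parts add up to $0$.
\item At $\xi_2$, the omitted zero has real part $Na/b+o(1)$ by \eqref{zeros}.
\item Over $\xi=\frac12$, the zeros with labels $2,\dots,2N-1$ are paired by $k_2\mapsto-\bar k_2-a/b$. Their real parts add up to $-(N-1)a/b$. The remaining zero is $k^0_2=(1-a)/2b$.
\end{itemize}
Hence $I^\pm\equiv(1+a)/2b$. Since $I^+-I^-=1/b$, we get $\Im G(\frac12)\ge(1+|a|)/2b$, as claimed. This proves Theorem \ref{thmC}(1).

\subsection*{Step (6): Convergence of the minimizers}
Let $f_n$ be as in Theorem \ref{thmC}(2), with multipliers $(\alpha_n,\beta_n)$. It suffices to argue along subsequences. By (A) and part (1), the $f_n$ converge weakly in $W^{2,2}$ to a stereographic image of $f^b$, up to invariance, with bounded conformal factors. The energies $\frac14\int e^{-2u_n}|\Delta f_n|^2$ converge as well, so the convergence is strong.

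\emph{The multipliers are bounded.} By (B), $\delta\Pi(f_n)$ is onto. So minimality gives $\delta^2\W_{\alpha_n,\beta_n}(f_n)\ge0$ on $\ker\delta\Pi(f_n)$. We use variations $X\circ f_n$ with smooth ambient fields $X$. For fixed $X$, the first two variations of $\W$ are bounded. Those of $\Pi$ converge, because they depend continuously in $L^2$ on the variations of the metric.

Suppose $|(\alpha_n,\beta_n)|\to\infty$. The normalized limit annihilates $\delta\Pi(f^b)$, so it is $(\pm1,0)$. Now
\[
\delta^2\Pi^1(f^b)(\varphi,\varphi)=\frac1{2\pi^2}\int e^{-2u}\varphi_x\varphi_y+O(\|\varphi\|_{L^2}^2).
\]
So $\pm\delta^2\Pi^1$ is positive definite on some $3$-dimensional space of fields $X$. This space meets $\ker\delta\Pi(f_n)$ non-trivially, and there $\delta^2\W_{\alpha_n,\beta_n}<0$ for large $n$. This is a contradiction.

\emph{Smooth convergence.} By \eqref{EL}, in its Euclidean form, the Willmore operator of $f_n$ is now bounded in $L^2$. Strong convergence to an embedding excludes curvature concentration, so (C) bounds the second fundamental forms. Elliptic regularity for the Gauss equation, \eqref{EL} and $\Delta f=2e^{2u}\vec H$ gives smooth convergence. It follows that $\beta_n\to\beta^b$, and we may assume $\alpha_n\to\alpha$.

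\emph{The limit is $\alpha^b$.} Write $f_n=(b_n,\psi_n)$ in the coordinates of Section \ref{class}. Let $\bar\psi_n$ be the rotational part of $\psi_n$, and $\varepsilon_n=\|\psi_n-\bar\psi_n\|$. Then $\varepsilon_n>0$ because $a_n>0$.

At $(b_n,\bar\psi_n)$ we have $\Pi^1=0$, and $\W$ and $\Pi^1$ are stationary in all non-rotational directions. By the Fredholm property, $(\psi_n-\bar\psi_n)/\varepsilon_n$ therefore converges to a non-rotational $\chi\ne0$ with $L_\alpha\chi=0$. Thus $|\alpha|\ge\alpha^b$ by Theorem \ref{thmA}, and $\alpha\,\delta^2\Pi^1(\chi,\chi)=L_0(\chi,\chi)>0$.

Applying part (1) to $(b_n,\bar\psi_n)$, Taylor's formula gives
\[
a_n=\tfrac12\varepsilon_n^2\big(\delta^2\Pi^1(\chi,\chi)+o(1)\big),\qquad\W(f_n)\ge w(b_n)+\tfrac12\varepsilon_n^2\big(L_0(\chi,\chi)+o(1)\big).
\]
Hence $\alpha>0$ and $\W(f_n)\ge w(b_n)+(\alpha+o(1))a_n$. On the other hand, deforming $f^{b_n}$ in the direction $Z$ gives a competitor of class $(a_n,b_n)$ with energy $w(b_n)+(\alpha^b+o(1))a_n$. So $\alpha\le\alpha^b$, and therefore $\alpha=\alpha^b$. This completes the proof of Theorem \ref{thmC}, and with it that of Theorem \ref{main}. \qed

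\end{document}
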